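# The Agol–Storm–Thurston conjecture and Huber's theorem for scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Agol, Storm and Thurston that a complete finite-volume 3-manifold with minimal boundary and scalar curvature $R\ge-6$ has volume at least $\frac12v_3\|DM\|$. We prove it in a scale-invariant integral form and determine the equality case. We also characterize the open 3-manifolds that carry a complete metric with $R_-\in L^{3/2}$. Such metrics are shown to be conformally parabolic when there are only finitely many homologically independent spheres. Finally, we obtain contractible 4-manifolds with no complete metric of nonnegative scalar curvature.

## 1. Results

Manifolds are smooth and orientable, and connected unless stated otherwise. Mean curvature $H$ is taken with respect to the outward normal, so Euclidean balls have $H>0$. Put $R_-=\max(-R,0)$ and, in dimension three,
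$$I(M,g)=\int_M (R_-/6)^{3/2}\,dv .$$
The simplicial volume $\|M\|\in[0,\infty]$ is the infimal $\ell^1$-norm of a locally finite real fundamental cycle. The constant $v_3$ is the volume of the regular ideal hyperbolic tetrahedron. The double of $M$ is $DM$, which means two copies of $M$ if $\partial M=\emptyset$.

**Theorem A.** *Let $(M^3,g)$ be complete, with $H\ge0$ on its boundary. The boundary may be empty or noncompact. Then*
$$I(M,g)\ \ge\ \tfrac12v_3\|DM\|.$$
*If the two sides are equal, finite and positive, then $g$ has constant negative curvature, finite volume and totally geodesic boundary.*

*In particular, $R\ge-6$ implies $\operatorname{Vol}(M,g)\ge\frac12v_3\|DM\|$. If the volume is finite, equality forces $g$ to be hyperbolic with totally geodesic boundary.*

This proves Conjecture 12.3 of [AST]. Nothing is assumed about the topology or the geometry at infinity. The nonorientable case follows by passing to the orientation cover.

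Huber [Hu] proved that a complete surface whose Gauss curvature has integrable negative part has finite topological type and is parabolic. The next two theorems are three-dimensional versions of these two conclusions.

A *decomposition* of an open 3-manifold is a locally finite family of disjoint spheres and tori that cuts it into compact pieces. We require that each piece, after its boundary spheres are capped by balls, is Seifert fibred or has a finite-volume hyperbolic interior. Let $\mathcal V(M)$ be the infimum, over decompositions, of the total volume of the hyperbolic pieces. Set $\mathcal V(M)=\infty$ if there is no decomposition.

**Theorem B.** *For every open 3-manifold $M$,*
$$\inf_{g\text{ complete}} I(M,g)=\mathcal V(M)\ \ge\ v_3\|M\|.$$
*Thus $M$ has a complete metric with $R_-\in L^{3/2}$ if and only if it has a decomposition with finitely many hyperbolic pieces. If $M$ has a complete metric with $R\geq 0$, it has a decomposition with none.*

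A Riemannian 3-manifold is *conformally parabolic* if, for every compact $K$, there are compactly supported Lipschitz functions $\varphi$ with $\varphi=1$ on $K$ and $\int|\nabla\varphi|^3$ arbitrarily small. Let $\sigma(M)$ be the dimension of the subspace of $H_2(M;\mathbb Q)$ spanned by embedded spheres. It is finite if $M$ is irreducible or $b_2(M)<\infty$.

**Theorem C.** *A complete open 3-manifold with $R_-\in L^{3/2}$ and $\sigma(M)<\infty$ is conformally parabolic. If it is conformal to a domain in a closed 3-manifold, the complement of that domain has at most $\sigma(M)+1$ points.*

The hypothesis on $\sigma$ cannot be dropped. The universal cover of $(S^1\times S^2)\#(S^1\times S^2)$ has a metric with $R>0$ and a linear isoperimetric inequality, and this metric is not conformally parabolic.

**Theorem D.** *A complete open 4-manifold with $R_-\in L^2$ is exhausted by compact domains whose boundary components are connected sums of graph manifolds. If it is the interior of a compact manifold $W$, then $\|\partial W\|=0$. In particular, some contractible 4-manifolds admit no complete metric with $R\ge0$.*

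### Previous results

For closed manifolds, Theorem A follows from Perelman's work [P]. Agol, Storm and Thurston [AST] treated compact manifolds with minimal boundary. Jiang and Vargas Pallete [JV] proved the volume comparison for $R\ge-6$ on manifolds that already carry a finite-volume hyperbolic metric. Their rigidity statement requires the metric to be asymptotically cusped or $C^2$-close to the hyperbolic one. McCormick [Mc] bounds the renormalized volume of asymptotically hyperbolic 3-manifolds by simplicial volume.

For $R\ge0$, Chodosh, Lai and Xu [CLX] constructed exhaustions with sphere or torus boundaries under bounded geometry. They deduced that contractible manifolds are $\mathbb R^3$ and that handlebodies have genus at most one. After work of Lott [L] and Yan–Zhu [YZ], You and Zhang [YoZ] removed the auxiliary geometric hypotheses. Their exhaustion theorem assumes $R\ge0$, one end and $b_1<\infty$. Theorem B needs only $R_-\in L^{3/2}$, allows any topology, and also describes the regions between the surfaces. For example, a contractible open 3-manifold other than $\mathbb R^3$ has $\|M\|=\infty$ [BF], so every complete metric on it has $\int R_-^{3/2}=\infty$.

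The higher-dimensional Huber theorems in [CH, MQ, CL] concern manifolds already assumed to be conformally flat or conformal to a domain in a closed manifold. The first part of Theorem C has no such assumption. The obstructions for contractible 4-manifolds in [CMM] require *uniformly* positive scalar curvature. Gromov [G2, §3.10.2] notes that no complete metrics with $R>0$ are known on interiors of manifolds with negatively curved boundary. Theorem D excludes them in dimension four.

### Method

In [CLX], inverse mean curvature flow gives a dichotomy. If the flow runs for a long time, Geroch monotonicity controls its level sets. If it escapes to infinity, a small perturbation at infinity traps almost area-minimizing surfaces, which are spheres or tori.

We use the first half of this idea for Theorem C. Our main ingredient is a conformal change that pinches the manifold near infinity at arbitrarily small cost in $\|R_-\|_{n/2}$. It creates enclosing surfaces of tiny area, as in the escaping case. We trap a minimizer using a weight of $\mu$-bubble type [G2], and show that cutting along it costs almost nothing on *either* side. (A related one-sided statement for $R>0$ is [Ch, Proposition 1.11].) This gives Theorems A, B and D.

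For Theorem C we run inverse mean curvature flow *inward* from the trapped surface. In that direction the flow cannot escape, and the small initial area forces it to run for a long time.

## 2. Pinching and trapping

In this section $3\le n\le7$. Let $(X^n,g)$ be complete and noncompact, with compact and possibly empty boundary. Assume $H\ge0$ and $R_-\in L^{n/2}$. Interiors and frontiers of subsets are taken relative to $X$.

**Lemma 1.** *For each $\varepsilon>0$ there are a compact set $K_0$ and a smooth family of metrics $g_\eta$, $\eta\in[0,1]$, conformal to $g$, with the following properties.*

* *(a) For $\eta>0$, the metric $g_\eta$ is complete, has $H\ge0$, and satisfies $\|(R_{g_\eta})_-\|_{L^{n/2}(g_\eta)}\le\|R_-\|_{L^{n/2}(g)}+\varepsilon$.*
* *(b) $R_{g_\eta}\ge-2$ outside $K_0$.*
* *(c) Every compact set lies in the interior of compact smooth domains whose frontiers have arbitrarily small $g_0$-area.*

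*Proof.* Put $p=\frac{n+2}{n-2}$ and $c=\frac{4(n-1)}{n-2}$. Choose $K_0$ and a smooth function $V>0$ with $V\ge R_-$ outside $K_0$ and $\|V\|_{n/2}<\varepsilon$. Since $\frac{p+1}{p-1}=\frac n2$, the function $F=V^{p/(p-1)}$ lies in $L^{(p+1)/p}$.

The functional
$$\int_X \frac c2|\nabla w|^2+\frac{|w|^{p+1}}{p+1}-Fw$$
is convex and coercive on the reflexive space $\{w\in L^{p+1}:\nabla w\in L^2\}$. It therefore has a minimizer, which we may replace by its absolute value. The minimizer solves weakly
$$-c\Delta w+w^p=F,\qquad \partial_\nu w=0\ \text{ on }\partial X. \tag{1}$$
Since $w\geq0$ and $-c\Delta w\le F$, the function $w$ is locally bounded. Elliptic regularity, the strong maximum principle and the Hopf lemma show that it is smooth and positive. Testing (1) with $w$ gives $\|w\|_{p+1}^p\le\|F\|_{(p+1)/p}$, that is,
$$\|w^{p-1}\|_{n/2}\le\|V\|_{n/2}<\varepsilon .$$

Set $w_\eta=w+\eta$ and $g_\eta=w_\eta^{p-1}g$. This metric is complete for $\eta>0$. The Neumann condition preserves the sign of $H$. Moreover,
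$$R_{g_\eta}w_\eta^{p}=F-w^p+Rw_\eta. \tag{2}$$
Hence $R_{g_\eta}w_\eta^{p-1}\ge R-w^{p-1}$. Since $dv_{g_\eta}=(w_\eta^{p-1})^{n/2}dv_g$, this proves (a).

At each point, either $V\le w_\eta^{p-1}$ or $w_\eta\le V^{1/(p-1)}$. Thus $Vw_\eta\le w_\eta^p+F$. Outside $K_0$, the right side of (2) is therefore at least $-w^p-w_\eta^p\ge-2w_\eta^p$. This proves (b).

For (c), note that the area element of $g_0$ is $w^q\,dA_g$, where $q=\frac{p+3}2<p+1$. Since $2(q-1)=p+1$, the function $w^{q-1}|\nabla w|$ is integrable.

Let $K\supset\partial X$ be compact. Take a smooth $\theta:\mathbb R\to[0,1]$ with $\theta=0$ on $(-\infty,1]$, $\theta=1$ on $[2,\infty)$ and $|\theta'|\le2$. By completeness, for each $L$ there is a smooth compactly supported $\zeta:X\to[0,1]$ with $\zeta=1$ on $K$ and $|\nabla\zeta|\le1/L$. For small $s>0$, the function $\varphi=\zeta\,\theta(w/s)$ equals $1$ on $K$, and
$$\int w^q|\nabla\varphi|\le4\int_{\{w<2s\}}w^{q-1}|\nabla w|+\frac{s^{q-p-1}}{L}\int w^{p+1}.$$
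Choose $s$ small and then $L$ large. The right side becomes arbitrarily small. By the coarea formula and Sard's theorem, a superlevel set of $\varphi$ proves (c). ∎

**Lemma 2.** *Fix the family $g_\eta$, a compact set $K\supset K_0\cup\partial X$, and $a\in(0,1)$. There are $\eta>0$, a compact connected domain $N$ containing $K$ in its interior, and smooth functions $h,U\ge0$ on $N$ with the following properties. The frontier $\Sigma$ of $N$ is smooth, and with respect to $g_\eta$,*
$$|\Sigma|<a,\qquad H_\Sigma=-h,\qquad \|U\|_{n/2}<a .$$
*Furthermore, for all smooth $\varphi$,*
$$\int_\Sigma 2|\nabla^\Sigma\varphi|^2+\Big(R_\Sigma+3-\frac{h^2}{n-1}\Big)\varphi^2\ge0, \tag{3}$$
$$2\int_\Sigma h\varphi^2\le\int_N4|\nabla\varphi|^2+U\varphi^2. \tag{4}$$

*Proof.* Enlarge $K$ to a connected smooth domain with $\partial X$ in its interior. Let $K'$ be a compact connected smooth domain with $K$ in its interior. The metrics $g_\eta$, $0\le\eta\le1$, form a compact family on $K'$. We may decrease $a$ in terms of this family.

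By Lemma 1(c), choose a compact domain $D\supset K'$, and then $\eta>0$, so that the frontier of $D$ has $g_\eta$-area less than $a$. From now on we use $g_\eta$.

*The weight.* Choose a smooth proper function $\rho\ge0$ with $\rho=0$ on $D$ and $|\nabla\rho|\le1$. Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,0]$, $\beta=1$ on $[1,\infty)$ and $0\le\beta'\le2$. For $0<\delta<1$, put
$$h=\frac{\delta\,\beta(\rho)}{1-\delta\rho/2}\qquad\text{on }\{\rho<2/\delta\}.$$
Then $2|\nabla h|\le h^2$ where $\rho\ge1$, and $2|\nabla h|\le12\delta$ where $\rho\le1$.

Let $U=12\delta\zeta$, where $\zeta$ is a fixed compactly supported cutoff equal to $1$ on $\{\rho\le1\}$. Choose $\delta$ small, with $2/\delta$ a regular value of $\rho$. Then
$$2|\nabla h|\le h^2+U,\qquad U\le1,\qquad\|U\|_{n/2}<a. \tag{5}$$
Since $h\to\infty$ as $\rho\to2/\delta$, there are $t_1<t_2<2/\delta$ such that $Y=\nabla\rho/|\nabla\rho|$ is smooth and satisfies $\operatorname{div}Y+h>0$ on $\{t_1\le\rho\le t_2\}$.

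*The minimizer.* Let $P$ denote perimeter, not counting $\partial X$. By BV compactness there is a minimizer $\Omega$ of
$$\mathcal A(\Omega)=P(\Omega)+\int_\Omega h\qquad\text{among }K\subset\Omega\subset\{\rho\le t_2\}.$$
Comparison with $D$ gives $P(\Omega)<a$. We show that $\Omega$ touches neither constraint.

The divergence theorem gives
$$\mathcal A(\Omega\cap\{\rho\le t_1\})\le\mathcal A(\Omega)-\int_{\Omega\cap\{\rho>t_1\}}(\operatorname{div}Y+h).$$
Hence $\Omega\subset\{\rho\le t_1\}$ up to a null set.

Next let $x$ be on the frontier of $K$, and suppose that $m(r)=|B_r(x)\setminus\Omega|$ is positive for all $r>0$. There is a uniform $r_0>0$ such that $B_{r_0}(x)\subset K'\setminus\partial X$, where $h=0$. Comparison with $\Omega\cup B_r(x)$ gives $P(\Omega;B_r(x))\le m'(r)$ for almost every $r<r_0$. The local isoperimetric inequality then gives $m^{(n-1)/n}\le Cm'$, so $m(r_0)\ge c_1>0$.

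On the other hand, $K\subset\Omega$, so the Poincaré inequality on $K'$ gives $|K'\setminus\Omega|\le CP(\Omega)\le Ca$. The constants are independent of $\eta$ and $a$, so this is a contradiction for small $a$. Thus $\Omega$ contains a neighbourhood of $K$.

Since $n\le7$, regularity theory for almost minimizing boundaries [Mag] shows that $\Omega$ is represented by a compact smooth domain $N$ with $H_\Sigma=-h$. The domain is connected, since a component missing $K$ could be discarded.

*Proof of (3).* The second variation of $\mathcal A$ and the Gauss equation give
$$0\le\int_\Sigma2|\nabla^\Sigma\varphi|^2+\big(R_\Sigma-R-|A|^2-h^2+2\partial_\nu h\big)\varphi^2 .$$
Now use $R\ge-2$, $|A|^2\ge h^2/(n-1)$ and (5).

*Proof of (4).* The function $\psi=h\varphi^2$ vanishes on $K$. So $N\cap\{\psi\le t\}$ is a competitor for each $t>0$. For almost every $t$, minimality gives
$$|\Sigma\cap\{\psi>t\}|+\int_{N\cap\{\psi>t\}}h\le|N\cap\{\psi=t\}|.$$
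Integrating in $t$ yields $\int_\Sigma\psi\le\int_N(|\nabla\psi|-h\psi)$. Therefore
$$2\int_\Sigma h\varphi^2\le\int_N(2|\nabla h|-2h^2)\varphi^2+4h|\varphi||\nabla\varphi|
\le\int_N4|\nabla\varphi|^2+(2|\nabla h|-h^2)\varphi^2,$$
and (5) finishes the proof. ∎

When $n=3$, apply (3) to the indicator function of a component $S$ of $\Sigma$. Gauss–Bonnet gives
$$\int_Sh^2\le8\pi\chi(S)+6|S|. \tag{6}$$
Since $|S|<1$, **every component of $\Sigma$ is a sphere or a torus.**

## 3. Compact pieces

Let $N$ be a compact 3-manifold whose boundary, possibly empty, consists of spheres and tori. By geometrization [P, KL], its prime and JSJ decompositions cut it into pieces of the kinds allowed in Section 1. Let $\operatorname{hv}(N)$ be the total volume of the hyperbolic ones. We use the following known results.

**(F1)** We have $v_3\|N,\partial N\|=\operatorname{hv}(N)=\frac12v_3\|DN\|$. Volumes of complete hyperbolic 3-manifolds have a positive lower bound [G1, So, T].

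**(F2)** For each $\varepsilon>0$, such an $N$ has a relative fundamental cycle $z$ with $|z|_1\le\|N,\partial N\|+\varepsilon$ and $|\partial z|_1\le\varepsilon$. This is Gromov's equivalence theorem for amenable boundary components [G1, B+].

**(F3)** If $S$ is a sphere or a torus, there is a constant $C_S$ such that every null-homologous real singular 2-cycle $b$ in $S$ bounds a chain of norm at most $C_S|b|_1$ [MM].

**(F4)** A closed 3-manifold $Y$ with $R\ge-6$ has volume at least $v_3\|Y\|$. This is due to Perelman [P]; see also [AST, KL].

Fact (F4) implies
$$I(Y,g)\ge v_3\|Y\|\qquad\text{for every closed }(Y^3,g). \tag{7}$$
Indeed, Hölder's inequality bounds the Yamabe constant of $g$ below by $-\|R_-\|_{3/2}$. If this constant is negative, the conformal metric with $R=-6$ has volume at most $I(Y,g)$. Otherwise $Y$ has a metric with $R\ge0$, and rescaling in (F4) gives $\|Y\|=0$.

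The next lemma is a version of the usual corner smoothing [Mi, AST] that allows noncompact boundary.

**Lemma 3.** *If $(M^3,g)$ is complete with $H\ge0$, then for each $\varepsilon>0$ the double $DM$ has a smooth complete metric $\tilde g$ with $I(DM,\tilde g)\le2I(M,g)+\varepsilon$.*

*Proof.* Write $g=dt^2+\gamma_t(x)$ on a collar of variable width, where $t$ is the distance to $\partial M$. For any metric of this form,
$$R=R_{\gamma_t}-\operatorname{tr}\gamma_t''+\tfrac34|\gamma_t'|^2-\tfrac14(\operatorname{tr}\gamma'_t)^2. \tag{8}$$
Take a locally finite partition of unity $\{\chi_\alpha\}$ on $\partial M$ with compact supports. Put $\delta=(\sum c_\alpha\chi_\alpha)^2$, where $0<c_\alpha\le1$. By decreasing the $c_\alpha$, we can make $\delta$ smaller than any prescribed positive continuous function. Both $|\nabla^2\delta|$ and $|\nabla\delta|^2/\delta$ are locally bounded, independently of the $c_\alpha$.

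Let $\Phi$ be smooth, even and convex, with $\Phi(s)=|s|$ for $|s|\ge1$. Set $f(x,t)=\delta(x)\Phi(t/\delta(x))$. On the layer $\{|t|\le\delta(x)\}$ of $DM$, replace the doubled metric by
$$\tilde g=dt^2+\gamma_{f(x,t)}(x).$$
This defines a smooth metric on $DM$. The quantities $f_t$, $\nabla_xf$, $\nabla_x^2f$ and $ff_{tt}$ are locally bounded, independently of the $c_\alpha$.

Hence the only possibly unbounded term in (8) for $\tilde g$ is $-f_{tt}\operatorname{tr}\gamma'_f$. Since $\operatorname{tr}\gamma'_0=-2H\le0$ and $f_{tt}\ge0$, this term is at least $-C(x)ff_{tt}$. So on the layer $R_{\tilde g}\ge-C'(x)$, with $C'$ locally bounded and independent of the $c_\alpha$. For small enough $c_\alpha$, the layer contributes less than $\varepsilon$ to $I$, and $\tilde g\ge g/2$. The last inequality gives completeness. ∎

**Lemma 4.** *Let $(N^3,g)$ be compact and let $U\ge0$ be smooth. Suppose that*
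$$\int_N8|\nabla\varphi|^2+U\varphi^2+2\int_{\partial N}H\varphi^2\ge0\qquad\text{for all }\varphi .$$
*Then $\big(\frac12v_3\|DN\|\big)^{2/3}\le I(N,g)^{2/3}+\frac16\|U\|_{3/2}$.*

*Proof.* The first eigenfunction $\varphi>0$ of this form satisfies $-8\Delta\varphi+U\varphi\ge0$, and $4\partial_\nu\varphi+H\varphi=0$ on $\partial N$. Hence $\varphi^4g$ has minimal boundary and scalar curvature at least $-(R_-+U)\varphi^{-4}$. Apply Lemma 3, inequality (7) and Minkowski's inequality. ∎

## 4. Proof of Theorem B

**Proposition 5.** *Let $(X^3,g)$ be complete, with finitely many components, compact boundary, $H\ge0$ and $I(X,g)<\infty$. Let $K$ be compact and $\varepsilon>0$. Then finitely many disjoint spheres and tori split $X$ as $N\cup X'$, where $N$ is compact and contains $K\cup\partial X$ in its interior. Moreover, $X'$ has a complete metric $g'$ with $H\ge0$ such that*
$$\tfrac12v_3\|DN\|+I(X',g')\le I(X,g)+\varepsilon .$$

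*Proof.* Treat each component separately. For a compact component, take $N$ to be the whole component and use Lemma 4 with $U=0$.

For a noncompact component, apply Lemma 1 so that $I(X,g_\eta)\le I(X,g)+\varepsilon/2$ for all $\eta>0$. Then apply Lemma 2. By (6), $\Sigma$ consists of spheres and tori.

Let $X'$ be the closure of $X\setminus N$, with $g'=g_\eta$. As the boundary of $X'$, the surface $\Sigma$ has mean curvature $h\ge0$.

As part of the boundary of $N$, it has mean curvature $-h$. Inequality (4), together with $H\geq0$ on $\partial X$, gives the hypothesis of Lemma 4. Thus
$$\tfrac12v_3\|DN\|\le\big(I(N,g_\eta)^{2/3}+a/6\big)^{3/2}.$$
Since $I(N,g_\eta)$ is bounded independently of $a$, the right side is at most $I(N,g_\eta)+\varepsilon/2$ for small $a$. ∎

**Step 1: $\mathcal V(M)\le I(M,g)$ for complete $g$.** We may assume $I(M,g)<\infty$. Fix a compact exhaustion $K_i$ of $M$. Apply Proposition 5 to $M$, then to the resulting $(X',g')$, and so on. At step $i$, use the error $2^{-i}\varepsilon$ and the part of $K_i$ not yet removed.

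This cuts $M$ along a locally finite family of spheres and tori into compact, possibly disconnected, manifolds $N_i$. The inequalities telescope, and (F1) gives
$$\sum_i\operatorname{hv}(N_i)\le I(M,g)+\varepsilon .$$
Decomposing each $N_i$ by geometrization proves the claim.

**Step 2: $v_3\|M\|\le\mathcal V(M)$.** Take a decomposition with pieces $P_j$. Choose relative fundamental cycles $z_j$ as in (F2), with errors $\varepsilon_j$.

On each cutting surface $S$, the boundary contributions from the two sides represent opposite fundamental classes. Their sum $b_S$ is therefore null-homologous. Fill it by a chain $c_S$ as in (F3). Then $\sum z_j-\sum c_S$ is a locally finite fundamental cycle of $M$.

Each piece has finitely many boundary components. So we can choose the $\varepsilon_j$ to make the norm of this cycle at most $\sum\|P_j,\partial P_j\|+\varepsilon$. Now apply (F1).

**Step 3: $\inf_g I(M,g)\le\mathcal V(M)$.** Take a decomposition. We first give each piece a metric that is a product near the boundary, with flat boundary tori and round boundary spheres. Its value of $I$ will exceed the hyperbolic volume of the piece (zero for a Seifert piece) by an arbitrarily small amount. We start with the capped pieces.

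* *Seifert pieces.* Choose a metric that is invariant under the local circle actions and is a flat product near the boundary. Shrinking the fibres keeps the curvature bounded and sends the volume to zero [CG].
* *Hyperbolic pieces.* In each cusp $dt^2+e^{-2t}\gamma$, replace $e^{-t}$ for $t\ge T$ by $e^{-T}k(t-T)$. Here $k>0$ is fixed, equals $e^{-s}$ near $s=0$, and is constant for $s\ge1$. Truncate at $t=T+2$. The modified region has bounded curvature and volume $O(e^{-2T})$.
* *Removing balls.* Cut off the $O(r^2)$ term of the metric in normal coordinates. This makes it flat on a tiny ball and keeps the curvature bounded. Then multiply by $(1+\kappa\chi(r)/r)^4$, where $\chi$ is a cutoff supported in that ball and equal to $1$ near its centre. The metric is scalar-flat where $\chi=1$, and the change in $I$ tends to zero with $\kappa$. Cut along the round totally geodesic sphere $r=\kappa$. Finally, make the warping function constant in a thin boundary layer, keeping its second derivative bounded.

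The spaces of flat metrics on $T^2$ and of round metrics on $S^2$ are path connected. At each cutting surface $S$, insert a neck $S\times[0,L]$ with metric $dt^2+\gamma_{t/L}$. Here $\gamma_s$ is a path of flat or round metrics that joins the two boundary metrics and is constant near its ends. By (8), $R_-=O(L^{-2})$, so the neck contributes $O(L^{-2})$ to $I$.

Choose summable errors and take every $L\ge1$. The resulting metric is complete, because a path of finite length crosses only finitely many necks.

Steps 1–3 prove the formula in Theorem B. The remaining assertions follow from the lower bound on hyperbolic volumes in (F1). ∎

## 5. Proof of Theorem A

For empty boundary, the inequality follows from (7) or Theorem B. In general, apply this case to the metrics on $DM$ given by Lemma 3.

Suppose that equality holds with a finite positive value. Then $g$ minimizes $I$ among complete metrics with $H\ge0$. Put $f=R_-^{1/2}$, so that $f\in L^3$ and $f\not\equiv0$. The function $s\mapsto(s_-)^{3/2}$ is $C^1$. Hence the first variation of $\int R_-^{3/2}$ in a compactly supported direction $k$ is
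$$\int_M-\tfrac32f\big(\operatorname{div}\operatorname{div}k-\Delta\operatorname{tr}k-\langle\operatorname{Ric},k\rangle\big)+\tfrac12f^3\operatorname{tr}k. \tag{9}$$
Variations supported in the interior give, in the sense of distributions,
$$\nabla^2f-(\Delta f)g-f\operatorname{Ric}-\tfrac13f^3g=0.$$
Since $fR=-f^3$, taking the trace gives $\Delta f=0$. Thus $f$ is smooth and positive in the interior, and
$$\nabla^2f=f\big(\operatorname{Ric}-\tfrac13Rg\big). \tag{10}$$
Along geodesics normal to $\partial M$, equation (10) is a linear ODE with smooth coefficients. So $f$ is smooth up to the boundary.

For the variation $(1+\tau\psi)^4g$, expression (9) equals
$$12\int_Mf\Delta\psi=12\int_{\partial M}(f\partial_\nu\psi-\psi\,\partial_\nu f). \tag{11}$$
If $\partial_\nu\psi=0$, both signs of $\tau$ preserve $H\ge0$. Hence $\partial_\nu f=0$.

We now use Yau's cutoff argument. Testing $\Delta f=0$ with $f^2\zeta^2$, where $\zeta$ is compactly supported, gives
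$$\int f|\nabla f|^2\zeta^2\le\int f^3|\nabla\zeta|^2 .$$
Completeness and $f\in L^3$ imply that $f$ is a positive constant. So the volume is finite. By (10), $g$ is Einstein, and therefore has constant negative curvature.

If $H>0$ at a boundary point, every $\psi$ supported near that point is admissible for small $|\tau|$. Choosing $\int_{\partial M}\partial_\nu\psi\ne0$ makes (11) nonzero, a contradiction. Hence $H=0$.

Finally, vary $g=dt^2+\gamma_t$ by replacing $\gamma_t$ with $\gamma_t(e^{\tau B}\cdot,\cdot)$, where $B$ is symmetric, trace-free and compactly supported. This preserves the area elements of the slices, and hence preserves $H$. The variation $k$ satisfies $\operatorname{tr}k=0$ and $k(\nu,\cdot)=0$. So (9) equals $\frac32f\int_{\partial M}\langle A,k\rangle$. Thus the trace-free part of $A$ also vanishes, and $\partial M$ is totally geodesic.

The statements about volume follow because $R\ge-6$ implies $I(M,g)\le\operatorname{Vol}(M,g)$. ∎

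## 6. Inward inverse mean curvature flow: proof of Theorem C

Write $\sigma=\sigma(M)$.

**Lemma 6.** *Let $D\subset M$ be a compact connected $C^1$ domain whose complement has no precompact component. Then $\partial D$ has at most $\sigma+1$ spherical components. In particular, $\chi(\partial D)\le2(\sigma+1)$.*

*Proof.* Let $S_i$ be the components of $\partial D$, with the boundary orientation. For $i\ne j$, there is a proper line in $M$ that enters $D$ through $S_i$, leaves through $S_j$, and otherwise misses $\partial D$. Intersecting with it shows that a relation $\sum a_i[S_i]=0$ forces $a_i=a_j$. So the space of relations has dimension at most one. ∎

We use the following results of Huisken and Ilmanen [HI, §1, Theorem 3.1, Lemma 4.2, §5]. Let $Z^3$ be complete, with a single end that is Euclidean. Let $E_0\subset Z$ be a smooth precompact open set. Then there is a proper, locally Lipschitz weak solution $u$ of inverse mean curvature flow with $E_0=\{u<0\}$. For $t>0$, the sets $E_t=\{u<t\}$ satisfy the following.

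* **(H1)** $E_t$ is precompact and outward minimizing, has $C^{1,\alpha}$ boundary, and satisfies $|\partial E_t|\le e^t|\partial E_0|$. Each component of $E_t$ meets $E_0$.
* **(H2)** Away from $E_0$, $|\nabla u|$ is bounded in terms of the local geometry and a lower bound for the distance to $E_0$. For almost every $t$, $H=|\nabla u|$ almost everywhere on $\partial E_t$.
* **(H3)** The function $W(t)=\int_{\partial E_t}H^2$ satisfies Geroch's inequality
$$W(T)+\frac12\int_0^TW\,dt\le W(0)+\int_0^T\Big(4\pi\chi(\partial E_t)-\int_{\partial E_t}R\Big)dt .$$

A possible initial jump to the minimizing hull of $E_0$ does not increase $W$.

**The initial surface.** Fix a family $g_\eta$ from Lemma 1. Let $K\supset K_0$ be any compact connected smooth domain. Let $K_1$ be another, containing $K$ in its interior. Apply Lemma 2 with $K_1$ and a small $a$, and use the resulting metric $g_\eta$.

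Add to $N$ the precompact components of its complement. This only discards components of $\Sigma$. By (6) and Lemma 6,
$$|\Sigma|<a,\qquad\int_\Sigma H^2\le16\pi(\sigma+1)+6. \tag{12}$$

**The flow.** Fix a small closed ball $B$ in the interior of $K$, with centre $o$. Let $Z=DN\setminus\{o\}$, and let $E_0$ be the interior of the second copy of $N$.

Keep $g_\eta$ on $N\setminus B$ and extend it smoothly over $E_0$ in any way. On $B\setminus\{o\}$, use a fixed cutoff to interpolate between $g_\eta$ and a fixed metric that makes $o$ a Euclidean end. The resulting metrics on $K_1\setminus\{o\}$ are uniformly controlled for $0\le\eta\le1$.

Let $u$ be the weak flow from $E_0$. It starts at $\Sigma$ and moves into $N$.

**The flow needs a long time to reach $K$.** Fix a compact neighbourhood $Q$ of $\overline{K\setminus B}$ in the interior of $K_1\setminus\{o\}$. The $L^1$ Hardy inequality on the Euclidean end and the Poincaré inequality on a fixed compact part of $K_1\setminus\{o\}$ give
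$$|E\cap Q|\le C\,P(E)\qquad\text{for all precompact }E\subset Z .$$
By (H2), $|\nabla u|\le C$ on $Q$. These constants are independent of $a$ and $\eta$.

For $x\in\overline{K\setminus B}$, the set $E_{u(x)+1}$ therefore contains a ball of fixed radius about $x$. By (H1), $ae^{u(x)}\ge c_0$ for a fixed $c_0\in(0,1)$. Thus
$$u\ge T:=\log(c_0/a)\qquad\text{on }\overline{K\setminus B}.$$
We take $a<c_0$. Every component of $E_T$ meets $E_0$, so $u\ge T$ on $B\setminus\{o\}$ as well.

**The capacity estimate.** For $0<t<T$, the set $D_t=N\setminus E_t$ is a compact domain in $M$ containing $K$. It is connected, because outward minimization excludes compact components of $Z\setminus E_t$. By (H1), each component of $M\setminus D_t$ meets $M\setminus N$, and so is not precompact. Lemma 6 gives $\chi(\partial E_t)\le2(\sigma+1)$.

Also $R\ge-2$ on $\partial E_t$, and $|\partial E_t|\le ae^t$. From (H3) and (12) we obtain
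$$\frac12\int_0^TW\,dt\le16\pi(\sigma+1)+6+8\pi(\sigma+1)T+2c_0 .$$

Define $\varphi=\min(u/T,1)$ on $N\setminus\{o\}$, $\varphi(o)=1$, and $\varphi=0$ on $M\setminus N$. This function is Lipschitz, compactly supported and equal to $1$ on $K$. Conformal invariance, the coarea formula and (H2) give
$$\int_M|\nabla\varphi|_g^3\,dv_g=T^{-3}\int_0^TW\,dt=O(T^{-2}).$$
As $a\to0$ we have $T\to\infty$. Hence $M$ is conformally parabolic.

Now suppose that $M$ is conformal to $Y\setminus\Lambda$, with $Y$ a closed manifold. Then $\Lambda$ has zero 3-capacity, and therefore Hausdorff dimension zero [HKM, Chapter 2]. In particular, it does not disconnect any connected open set. Any $k$ distinct points of $\Lambda$ are the centres of disjoint small balls whose boundary spheres miss $\Lambda$. The argument of Lemma 6 shows that these spheres span a subspace of $H_2(M;\mathbb Q)$ of dimension at least $k-1$. So $k\le\sigma+1$. ∎

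## 7. Proof of Theorem D

Apply Lemmas 1 and 2 with $n=4$ and an arbitrarily large compact set $K$. By (3), the operator $-8\Delta_\Sigma+R_\Sigma+3$ is nonnegative on each component $S$ of $\Sigma$.

Let $\varphi>0$ be its first eigenfunction on $S$. The metric $\varphi^4g_\eta|_S$ has scalar curvature at least $-3\varphi^{-4}$. By (7),
$$v_3\|S\|\le2^{-3/2}|S|<a .$$
For small $a$, (F1) shows that $S$ has no hyperbolic piece. So $S$ is a connected sum of graph manifolds and $\|S\|=0$. This gives the exhaustion.

If $M=\operatorname{int}W$, choose $K$ to contain the complement of a collar of $\partial W$. The collar projection sends $[\Sigma]$ to $[\partial W]$. Hence $\|\partial W\|\le\|\Sigma\|=0$.

For the last assertion we use a classical construction. Take a hyperbolic slice knot, such as $6_1$. To the exterior of a slice disc in $B^4$, attach a 2-handle along a meridian with framing $-k$. The exterior is a homology circle whose fundamental group is normally generated by the meridian, so the result $W$ is contractible. Its boundary is $1/k$ surgery on the knot, which is hyperbolic for large $k$ [T]. Thus $\|\partial W\|>0$, and every complete metric on $\operatorname{int}W$ has $\int R_-^2=\infty$. ∎
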